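\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{Entropy numbers under complex interpolation\\ and the approximation problem for $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\maketitle

\begin{abstract}
We construct Banach couples $(X_0,X_1)$, $(Y_0,Y_1)$ and an operator $T$ whose entropy numbers, both from $X_0$ to $Y_0$ and from $X_1$ to $Y_1$, are $O(k^{-\alpha})$ for some $\alpha>0$, but which is not compact from $[X_0,X_1]_\theta$ to $[Y_0,Y_1]_\theta$ for any $\theta\in(0,1)$. This gives a negative answer to the compactness problem for the complex interpolation method, which goes back to Calder\'on's paper of 1964. The same construction shows that $H^\infty$ does not have the approximation property.
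\end{abstract}

\section{Introduction}

For a bounded linear operator $T$ between Banach spaces $X$ and $Y$, and $k\in\N$, the entropy number $e_k(T)$ is the infimum of the radii $\varepsilon$ for which $2^{k-1}$ balls of radius $\varepsilon$ in $Y$ suffice to cover the image of the unit ball of $X$. Compactness of $T$ amounts to $e_k(T)\to0$. A general reference is \cite{CS}.

Once these numbers are known for two pairs of spaces, one would like to find them for the intermediate spaces by interpolation. Kaewtem and Netrusov \cite{KN} determined them for a class of diagonal operators between Orlicz sequence spaces by a direct combinatorial argument. As an obstacle to going further, they point to the example of Edmunds and Netrusov \cite{EN}, which shows that the expected inequality for entropy numbers fails for the real interpolation method. Compactness itself does survive real interpolation, by theorems of Cwikel \cite{Cw} and of Cobos, K\"uhn and Schonbek \cite{CKS}.

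For the complex method even the qualitative question has been a long-standing problem: if $T:X_0\to Y_0$ is compact and $T:X_1\to Y_1$ is bounded, must $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ be compact? Calder\'on \cite{Cal} proved this under an approximation hypothesis on $(Y_0,Y_1)$. Cwikel and Kalton \cite{CK} proved it in several further cases, for instance when $X_0$ is a UMD space. Cwikel, Krugljak and Masty{\l}o \cite{CKM} reduced the general problem to particular couples of spaces of Fourier coefficients.

We show that the answer is negative, even if $T$ is compact at both ends with a power rate. More precisely (see Theorem \ref{main}), there are $\alpha>0$ and an operator $T$ between two Banach couples such that
\begin{equation}\label{intro}
e_k(T:X_s\to Y_s)\le Ck^{-\alpha}\quad(s=0,1),\qquad
\inf_{k}e_k\bigl(T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta\bigr)>0\quad(0<\theta<1).
\end{equation}

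The construction also settles a second problem. Since Enflo's example \cite{En} of a space without the approximation property, it has been asked whether the space $H^\infty$ of bounded analytic functions on the disc has this property (see \cite{Pe}). Bourgain and Reinov \cite{BR} showed that it does ``up to a logarithm''. We prove that $H^\infty$ fails the approximation property (see Theorem \ref{AP}). We know of no earlier solution of either problem.

Both theorems come from one family of polynomials in two variables (see Proposition \ref{key}), which is built by a recursion on a tree. Each vertex carries a point of an $m$-dimensional torus. This point runs along a closed line whose direction records the approximate positions of the points at the children of the vertex. For any two of the directions used, some character is analytic along the first and anti-analytic along the second. An approximate position takes about $m\log m$ bits to record, whereas $2^{m(m-1)/2}$ directions are available. The recursion can therefore be continued to any depth without changing its upper levels, and this yields compactness.

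Several ingredients are borrowed. Our couples are variants of those of Janson \cite{Ja} and of \cite{CKM}. The use of a trace to disprove the approximation property is due to Enflo \cite{En} (see also \cite{Da}). Lemma \ref{maurey} is Maurey's empirical method (see \cite{Ca}), and Lemma \ref{dir} is the classical way of counting threshold functions (see \cite{Mu}). The functions in the proof of Proposition \ref{key} are Hardy martingales \cite{Ga}, transferred to the circle as in \cite{Bo}.

\section{Definitions and notations}

All spaces are complex, $\log=\log_2$, and $C$ denotes constants whose value may change from one occurrence to the next. We put $\T=\R/\Z$ and $\ee(t)=e^{2\pi\ii t}$. The unit disc is $\D$, and $\sigma$ is normalised arc length on $\partial\D$. A \emph{polynomial} in $z$, or in $z$ and $w$, is a Laurent polynomial regarded as a function on $\partial\D$ or $\partial\D\times\partial\D$. It has \emph{degree at most $N$} in $z$ if all exponents of $z$ lie in $[-N,N]$.

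\begin{defn}
Let $(X_0,X_1)$ be a Banach couple. Consider the bounded continuous functions $f$ from the strip $0\le\operatorname{Re}\lambda\le1$ to $X_0+X_1$ which are analytic inside the strip and for which $t\mapsto f(s+\ii t)$ belongs to $C_0(\R,X_s)$ for $s=0,1$. The space $[X_0,X_1]_\theta$ consists of the values $f(\theta)$, with the quotient norm induced by $\max_s\sup_t\|f(s+\ii t)\|_{X_s}$.
\end{defn}

For such $f$, the norm of $f(\theta)$ is at most the Poisson integral of the boundary norms (\cite{BL}, Lemma 4.3.2). For fixed $\theta$ the Poisson kernels of the strip are bounded, so
\begin{equation}\label{poisson}
\|f(\theta)\|_{[X_0,X_1]_\theta}\le C_\theta\sum_{s=0,1}\int_\R\|f(s+\ii t)\|_{X_s}\,dt .
\end{equation}

\begin{defn}
A Banach space has the \emph{approximation property} if its identity operator can be approximated, uniformly on any given compact set, by bounded operators of finite rank.
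\end{defn}

A \emph{kernel} is a bounded function $B$ on a product $I\times J$. Its \emph{rows} are the functions $B(x,\cdot)\in\ell_\infty(J)$.

\begin{defn}\label{tame}
A kernel $B$ is \emph{tame} if there is a constant $C$ with the following property. For every $l\in\N$ there are a square matrix $(B_{pq})$ of order at most $2^{C^l}$, with $|B_{pq}|\le C$, and functions $\lambda_p$ on $I$ and $\mu_q$ on $J$, with $\sum_p|\lambda_p|\le1$ and $\sum_q|\mu_q|\le1$, such that
\[
\Bigl|B(x,y)-\sum_{p,q}\lambda_p(x)B_{pq}\mu_q(y)\Bigr|\le C2^{-l}\qquad(x\in I,\ y\in J).
\]
\end{defn}

\begin{rem}\label{tamerem}
~
\begin{enumerate}
\item Tameness is preserved by complex conjugation and by multiplying the rows by scalars of modulus at most $1$. It is preserved by sums, as one sees by forming block diagonal matrices. If $B$, $\lambda_p$ and $\mu_q$ are Borel functions, it is also preserved by averaging in $x$ and in $y$ against probability measures.
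\item Let $h_{nk}$, $n,k\in\N$, be functions on $\partial\D\times\partial\D$. Suppose that, with $p=\max\{n,k\}$, we have $|h_{nk}|\le C2^{-p}$ and that $h_{nk}$ has Lipschitz constant at most $2^{C^p}$. Then $((n,z),(k,w))\mapsto h_{nk}(z,w)$ is tame: discard the blocks with $p>l$, and round $z$ and $w$ to a fine grid in the others. In particular this applies to polynomials with $|h_{nk}|\le C2^{-p}$ and degree at most $2^{C^p}$.
\end{enumerate}
\end{rem}

\section{Preliminary results}

\begin{lem}\label{maurey}
Let $B$ be tame. There are $C$ and $\alpha>0$ such that, for every $k\in\N$, the closed absolutely convex hull of the rows of $B$ can be covered by $2^{k-1}$ balls of radius $Ck^{-\alpha}$ in $\ell_\infty(J)$.
\end{lem}

\begin{proof}
Fix $l$, and let $N$ be the order of the matrix in Definition \ref{tame}. Each element of the hull lies within $C2^{-l}$ of a function $\sum_{p,q}\lambda_pB_{pq}\mu_q$ with constants $\lambda_p$ satisfying $\sum|\lambda_p|\le1$. The vector $\lambda$ is the expectation of a random vector whose values are $0$ or a unit coordinate vector multiplied by $\pm2$ or $\pm2\ii$. Let $\lambda'$ be the average of $M=\lceil C4^l\log 2N\rceil$ independent copies. By Hoeffding's inequality, with positive probability $|\sum_p(\lambda_p-\lambda'_p)B_{pq}|\le2^{-l}$ for all $q$. There are at most $(4N+1)^M\le2^{C^l}$ possible values of $\lambda'$. Hence $2^{C^l}$ balls of radius $C2^{-l}$ cover the hull, for every $l$, and the assertion follows.
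\end{proof}

\begin{lem}\label{dir}
For every $m\in\N$ there is a set $\Xi\subset\{1,\dots,4^{m-1}\}^m$ with $2^{m(m-1)/2}$ elements and the following property. For any distinct $\xi,\xi'\in\Xi$ there is $\chi=\chi(\xi,\xi')\in\{-1,0,1\}^m$ such that
\[
\chi\cdot\xi>0>\chi\cdot\xi'.
\]
\end{lem}

\begin{proof}
Put $\xi_1=1$. Suppose that the $2^j$ subset sums of $\xi_1,\dots,\xi_j$ are distinct multiples of $2^{1-j}$. Choose any one of them, say $s$, and put $\xi_{j+1}=s+2^{-j}$. The new subset sums are odd multiples of $2^{-j}$, so the hypothesis persists. This produces $\prod_{j<m}2^j$ vectors, and $\xi_j\le2^{j-1}$ for each of them.

Let $\xi$ and $\xi'$ first differ at the place $j+1$, where the sums $s$ and $s'$ were chosen. If $s>s'$, then $\xi_{j+1}>s>\xi'_{j+1}$. We take for $\chi$ the $(j+1)$st unit vector minus the indicator of the subset with sum $s$. If $s<s'$, we take $-\chi(\xi',\xi)$. Finally, we multiply all vectors by $2^{m-1}$.
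\end{proof}

We now describe the recursion. Let $V_n$ be the set of words of length at most $n$ in the letters $1,\dots,8$, including the empty word $\emptyset$. The \emph{level} of $v$ is its length $|v|$, and its \emph{children} are $v1,\dots,v8$. We write $u\prec v$ if $u$ is a proper descendant of $v$, or if $u$ has the smaller letter at the first place where the two words have different letters. This is a linear order on each $V_n$.

Put $m_j=8^{j+5}$ for $j\ge0$. Divide $\T$ into $m_j^2$ equal half-open arcs, starting at $0$, and call the products of $m_j$ such arcs the \emph{cells} of $\T^{m_j}$. If $x,y$ lie in the same cell and $\chi\in\{-1,0,1\}^{m_j}$, then
\begin{equation}\label{cell}
|1-\ee(\chi\cdot(x-y))|\le2\pi/m_j\le2^{-j-1}.
\end{equation}
Let $\Xi_j$ be the set from Lemma \ref{dir} for $m=m_j$, and single out an element $\xi_j^*\in\Xi_j$. The number of $8$-tuples of cells of $\T^{m_{j+1}}$ is
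\[
m_{j+1}^{16m_{j+1}}=2^{384(j+6)m_j}<2^{m_j(m_j-1)/2}.
\]
We may therefore fix an injection from the set of these $8$-tuples into $\Xi_j\setminus\{\xi_j^*\}$.

A \emph{configuration of depth $n\ge1$} is a family $x=(x_v)_{v\in V_n}$ with $x_v\in\T^{m_{|v|}}$. If $|v|<n$, the \emph{label} $\xi_v(x)$ is the image under our injection of the tuple of cells containing $x_{v1},\dots,x_{v8}$. If $|v|=n$, we put $\xi_v(x)=\xi_n^*$.

Let $x$ and $y$ be configurations whose depths are at least $h$. A vertex $v\in V_h$ is \emph{matched} if $x_v$ and $y_v$ lie in the same cell. Put
\[
\zeta_v=\begin{cases}
0&\text{if }\xi_v(x)=\xi_v(y),\\
\ee\bigl(\chi\cdot(x_v-y_v)\bigr),\quad\chi=\chi(\xi_v(x),\xi_v(y)),&\text{otherwise.}
\end{cases}
\]
For $|v|<h$, the two labels agree exactly when all children of $v$ are matched. Let $i(v)$ be the least $i$ for which $vi$ is unmatched, with $i(v)=8$ if there is none. Given \emph{terminal values} $R_v\in\C$ for $|v|=h$, define recursively
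\begin{equation}\label{rec}
Q_v=\frac18\sum_{i\le i(v)}R_{vi},\qquad R_v=Q_v+(1-Q_v)\zeta_v\qquad(|v|<h).
\end{equation}
The terminal values are \emph{admissible} if $|R_v|\le1$ for all $v$ of level $h$, and $|1-R_v|\le2^{-h}$ for the matched ones. We write $R_v^{[l]}$ for the numbers obtained from the terminal values $1$ at level $l$.

Put $W_\emptyset=1$. Put $W_{vi}=W_v$ if $v1,\dots,v(i-1)$ are all matched, and $W_{vi}=0$ otherwise. Thus $W_v$ depends only on which vertices $u\prec v$ are matched, and $W_v=1$ if all of them are. Iterating (\ref{rec}) gives
\begin{equation}\label{expand}
R_\emptyset=\sum_{|v|<h}8^{-|v|}W_v(1-Q_v)\zeta_v+8^{-h}\sum_{|v|=h}W_vR_v .
\end{equation}

\begin{lem}\label{stable}
For admissible terminal values at level $h$ we have $|1-Q_v|\le2$ for $|v|<h$, $|R_\emptyset|\le5$, and
\[
|R_\emptyset-R_\emptyset^{[l]}|\le2^{2-l}\qquad(0\le l\le h).
\]
\end{lem}

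\begin{proof}
Put $U_v=1-R_v$. Then
\[
U_v=(1-\zeta_v)(1-Q_v),\qquad 1-Q_v=1-\frac{i(v)}8+\frac18\sum_{i\le i(v)}U_{vi}.
\]
We claim that $|U_v|\le4$ for all $v$, and that $|U_v|\le2^{-|v|}$ for matched $v$. This holds at level $h$. Let $|v|=j<h$, and assume the claim for the children of $v$. Since $vi$ is matched for $i<i(v)$,
\[
|1-Q_v|\le\frac{8-i(v)}8+\frac{i(v)-1}{16}+\frac48\le2,
\]
so $|U_v|\le4$. If $v$ is matched and its two labels differ, then (\ref{cell}) gives $|U_v|\le2^{-j}$. If the labels agree, then $\zeta_v=0$ and all children are matched, so $|U_v|\le2^{-j-1}$. This proves the claim and the first two assertions.

Next put $D_v=R_v-R_v^{[l]}$ for $|v|\le l$. We claim that $|D_v|\le4\cdot2^{|v|-l}$ for all $v$, and that $|D_v|\le2^{-l}$ for matched $v$. At level $l$ we have $D_v=-U_v$, so this is already proved. For $|v|=j<l$,
\[
D_v=(1-\zeta_v)\cdot\frac18\sum_{i\le i(v)}D_{vi},\qquad
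\Bigl|\frac18\sum_{i\le i(v)}D_{vi}\Bigr|\le2^{-l}+\frac48\,2^{j+1-l}\le2\cdot2^{j-l}.
\]
Hence $|D_v|\le4\cdot2^{j-l}$. If $v$ is matched and its labels differ, then $|D_v|\le2^{-l}$ by (\ref{cell}). If the labels agree, then $D_v$ is the average of $D_{vi}$ over eight matched children, and again $|D_v|\le2^{-l}$. The case $v=\emptyset$ completes the proof.
\end{proof}

Define a kernel $A^\circ$ on pairs of configurations of arbitrary depths as follows. Let $h$ be the smaller of the two depths. If the depths are equal, take the terminal values $1$ at level $h$. If they differ, then exactly one of the two labels at each vertex of level $h$ is $\xi_h^*$, and we take the terminal values $R_v=\zeta_v$. Both choices are admissible, and we put $A^\circ(x,y)=R_\emptyset$.

\begin{lem}\label{Atame}
The kernel $A^\circ$ is tame, with Borel functions $\lambda_p$ and $\mu_q$.
\end{lem}

\begin{proof}
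Fix $l$. Replace $A^\circ(x,y)$ by $R_\emptyset^{[l]}$ whenever both depths are at least $l$. By Lemma \ref{stable} this changes the kernel by at most $2^{2-l}$. The new kernel depends on a configuration of depth $n$ only through $\min\{n,l\}$ and the points at levels at most $l$.

Subdivide each side of each cell at these levels into $4^lm_l$ equal parts. This sorts the configurations into at most $l(4^lm_l^3)^{m_l\sharp V_l}\le2^{C^l}$ Borel classes. If $x$ and $y$ move within their classes, the labels and matched vertices that are used do not change, and each $\zeta_v$ changes by at most $\delta=4\pi4^{-l}$. Recall that $1-R_v=(1-\zeta_v)(1-Q_v)$, where both factors have modulus at most $2$. So the change in $R_v$ is at most $2\delta$ plus twice the largest change at a child, and $R_\emptyset$ changes by at most $3\cdot2^l\delta\le C2^{-l}$. We take the indicators of the classes as $\lambda_p$ and $\mu_q$.
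\end{proof}

Next we parametrise some configurations of depth $n$ by the torus $\T^{V_n}$. List $V_n$ as $v_1\prec\dots\prec v_N$, call the vertices of level $n$ \emph{leaves}, and put
\[
m=m_n,\qquad q=2^{m^2},\qquad M_s=q\,2^{3m}m^{6s}\quad(0\le s\le N).
\]
Note that $2N\le m$ and $M_N\le q^2$. For $t\in\T^{V_n}$ we define the configuration $x(t)$ by induction along $\prec$:
\begin{equation}\label{param}
x_v(t)=t_v\,\nu_v(t),\qquad
\nu_v(t)=\begin{cases}\xi_v(x(t))&\text{if }|v|<n,\\ mq\,\xi_n^*+\pi_v(t)&\text{if }|v|=n.\end{cases}
\end{equation}
Here, for a leaf $v=v_s$, the vector $\pi_v(t)\in\{0,\dots,q-1\}^m$ is an injective function of the tuple $(\lfloor M_st_u\rfloor)_{u\prec v}$, where $t_u\in[0,1)$. Such a function exists because $M_s^N\le q^m$.

The vector $\nu_v(t)$ depends only on the coordinates $t_u$ with $u\prec v$, and its entries are integers in $[1,M_0]$. Moreover, $|\chi\cdot\pi_v|<mq$ for $\chi\in\{-1,0,1\}^m$. Hence, at every vertex,
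\begin{equation}\label{sign}
\chi\cdot\nu_v(t)\text{ has the sign of }\chi\cdot\xi_v(x(t))\text{ whenever the latter is non-zero.}
\end{equation}

For a leaf $v=v_s$, we say that $t,t'\in\T^{V_n}$ are \emph{$v$-close} if the distance from $t_u$ to $t'_u$ in $\T$ is at most $1/M_s$ for every $u\prec v$. This condition depends only on $t-t'$.

\begin{lem}\label{close}
Let $v$ be a leaf.
\begin{enumerate}
\item[\textnormal{(i)}] If $t$ and $t'$ are not $v$-close, then $\nu_v(t)\ne\nu_v(t')$.
\item[\textnormal{(ii)}] There is a Borel set $B_v\subset\T^{V_n}$ of measure at most $4^{-n}$ such that $W_v=1$ for the pair $x(t),x(t')$ whenever $t\notin B_v$ and $t,t'$ are $v$-close.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the injectivity in the definition of $\pi_v$. For (ii), write $v=v_s$. Let $B_v$ be the set of those $t$ for which some $t_u$ with $u\prec v$ lies within $1/M_s$ of
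\begin{itemize}
\item[(a)] a multiple of $1/M_{s-1}$, or
\item[(b)] a multiple of $1/(\nu m_{|u|}^2)$, where $\nu$ is an entry of $\nu_u(t)$.
\end{itemize}
Since $\nu_u(t)$ does not depend on $t_u$, the measure of $B_v$ is at most
\[
2N\frac{M_{s-1}}{M_s}+2Nm^3\frac{M_0}{M_s}\le2m^{-2}\le4^{-n}.
\]
Let $t\notin B_v$, and let $t'$ be $v$-close to $t$. We show by induction along $\prec$ that every $u\prec v$ is matched. First, $\nu_u(t)=\nu_u(t')$. If $u$ is not a leaf, this holds because its children are matched. If $u=v_{s'}$ is a leaf, it holds because (a) fails and $M_{s'}$ divides $M_{s-1}$. Since (b) fails, $t_u\nu_u$ and $t'_u\nu_u$ then lie in the same cell.
\end{proof}

The next proposition contains everything that will be used in Section 4.

\begin{prop}\label{key}
There are increasing integers $N_n$, with $8^n\le N_n\le2^{C^n}$, and polynomials $a_{nk}(z,w)$, $n,k\in\N$, of degree at most $N_n$ in $z$ and at most $N_k$ in $w$, with the following properties.
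\begin{enumerate}
\item[\textnormal{(i)}] We have $|a_{nk}|\le5$, and the kernel $((n,z),(k,w))\mapsto a_{nk}(z,w)$ is tame.
\item[\textnormal{(ii)}] If $n\ne k$, then $a_{nk}$ contains only monomials $z^jw^l$ with $j\ge1$ and $l\ge1$.
\item[\textnormal{(iii)}] We have $a_{nn}=d_n+g_n-r_n$, where
\begin{itemize}
\item $d_n$ contains only monomials with $j+l=0$, $0\le d_n\le1$, and $d_n(z,z)\ge3/4$;
\item $g_n$ contains only monomials with $j+l\ge1$;
\item $0\le r_n(z,w)\le b_n(z)\le1$ for a polynomial $b_n$ with $\int b_n\,d\sigma\le4^{-n}$.
\end{itemize}
\item[\textnormal{(iv)}] There are polynomials $a_n'$ and $a_n''$, each within $2^{3-n}$ of $a_{nn}$ in the uniform norm, such that $a_n'$ contains only monomials with $j\ge1$, and $a_n''$ only monomials with $l\ge1$.
\end{enumerate}
All polynomials in \textnormal{(iii)} and \textnormal{(iv)} have degree at most $N_n$ in each variable.
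\end{prop}

\begin{proof}
We first define functions of $(t,t')\in\T^{V_n}\times\T^{V_k}$ by applying the recursion to $x=x(t)$ and $y=x(t')$. Let $\Gamma_n$ be the set of non-zero vectors in $\Z^{V_n}$ whose last non-zero coordinate, in the order $\prec$, is positive. Consider a function
\begin{equation}\label{term}
g\,\ee(p\,t_v+p't'_v),
\end{equation}
where $g$ and the integers $p,p'$ are bounded Borel functions of the coordinates $t_u,t'_u$ with $u\prec v$. Its Fourier coefficient at $(\gamma,\gamma')$ vanishes unless $\gamma$ and $\gamma'$ are zero at all vertices after $v$ and $(\gamma_v,\gamma'_v)$ is a value taken by $(p,p')$ where $g\neq0$. Therefore the spectrum of (\ref{term}) lies in $\{\gamma\in\Gamma_n\}$ if $p\ge1$, and in $\{\gamma'\in\Gamma_k\}$ if $p'\ge1$. When $n=k$, it lies in $\{\gamma+\gamma'\in\Gamma_n\}$ if $p+p'\ge1$.

By (\ref{param}) and (\ref{sign}), a non-zero $\zeta_v$ equals $\ee(pt_v+p't'_v)$ with
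\[
p=\chi\cdot\nu_v(t)\ge1,\qquad p'=-\chi\cdot\nu_v(t')\ge1 .
\]
Each terminal value $R_v$ used below depends only on the coordinates at vertices $u\preceq v$. Hence $W_v$ and $Q_v$ depend only on the coordinates at vertices $u\prec v$, and every term of the first sum in (\ref{expand}) has the form (\ref{term}) with $p,p'\ge1$.

For $n\ne k$, put $A_{nk}(t,t')=A^\circ(x(t),x(t'))$. The terminal values are the $\zeta_v$, so the terms of the second sum in (\ref{expand}) also have this form. Thus the spectrum of $A_{nk}$ lies in $\Gamma_n\times\Gamma_k$.

For $n=k$, we use three admissible choices of terminal values at the leaves. Let $\chi_1$ be the first unit vector. The choices $R_v=\ee(\chi_1\cdot(x_v-y_v))$ and $R_v=\ee(-\chi_1\cdot(x_v-y_v))$ give functions $R_\emptyset=A'_n$ and $R_\emptyset=A''_n$. The entries of $\nu_v$ are positive, so their spectra lie in $\{\gamma\in\Gamma_n\}$ and $\{\gamma'\in\Gamma_n\}$, respectively.

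The third choice defines $A_{nn}$. If $t$ and $t'$ are $v$-close, put $R_v=1$. Otherwise Lemma \ref{close}(i) provides a unit coordinate vector or its negative, $\chi$, with $\chi\cdot(\nu_v(t)-\nu_v(t'))\ge1$, and we put $R_v=\ee(\chi\cdot(x_v-y_v))$. In this case $p+p'\ge1$. By (\ref{expand}),
\[
A_{nn}=\Delta_n+G_n-E_n,
\]
where the spectrum of $G_n$ lies in $\{\gamma+\gamma'\in\Gamma_n\}$ and
\[
\Delta_n=8^{-n}\sum_{|v|=n}\mathbf 1_{\{v\text{-close}\}},\qquad
E_n=8^{-n}\sum_{|v|=n}\mathbf 1_{\{v\text{-close}\}}(1-W_v).
\]
The function $\Delta_n$ takes values in $[0,1]$ and depends only on $t-t'$. It equals $1$ if all coordinates of $t-t'$ are within $q^{-2}$ of $0$. By Lemma \ref{close}(ii),
\[
0\le E_n(t,t')\le\beta_n(t):=8^{-n}\sum_{|v|=n}\mathbf 1_{B_v}(t)\le1,\qquad\int\beta_n\le4^{-n}.
\]
By Lemma \ref{stable}, $|A_{nk}|\le5$ for all $n,k$, and each of $A_{nn}$, $A_n'$, $A_n''$ is within $2^{2-n}$ of $A^\circ(x(t),x(t'))$.

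We now pass to polynomials. On $\T^{V_n}$, convolve in every coordinate with the Fej\'er kernel of degree $D=q^3$, where $q=2^{m_n^2}$. Then substitute
\[
\ee(t_{v_s})=z^{(2D+1)^{s-1}}\qquad(1\le s\le\sharp V_n).
\]
Do the same with $t'\in\T^{V_k}$ and $w$, using the parameters that belong to $k$. In this way $A_{nk},A'_n,A''_n,\Delta_n,G_n,E_n,\beta_n$ become $a_{nk},a'_n,a''_n,d_n,g_n,r_n,b_n$. The degree in $z$ is at most $N_n:=(2D+1)^{\sharp V_n}\le2^{C^n}$.

The frequency $\gamma$ becomes the exponent $\sum_s\gamma_{v_s}(2D+1)^{s-1}$. On vectors with entries in $[-2D,2D]$, this linear function is positive on $\Gamma_n$ and negative on $-\Gamma_n$. This gives all the assertions about monomials, and also $\int b_n\,d\sigma=\int\beta_n$. Pointwise inequalities are preserved because the Fej\'er kernel is a probability density. Its mass outside $[-\delta,\delta]$ is at most $1/(2D\delta)$. Taking $\delta=q^{-2}/2$, we obtain
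\[
d_n(z,z)=d_n(1,1)\ge1-2\,\sharp V_n/q\ge3/4 .
\]

Finally, the same averaging applied to $A^\circ(x(t),x(t'))$ yields a tame kernel, by Lemma \ref{Atame} and Remark \ref{tamerem}(1). It differs from $(a_{nk})$ only in the blocks $n=k$, and there by polynomials of degree at most $N_n$ and modulus at most $2^{2-n}$. So $(a_{nk})$ is tame by Remark \ref{tamerem}.
\end{proof}

\section{Main results and some consequences}

\begin{thm}\label{main}
There are Banach couples $(X_0,X_1)$ and $(Y_0,Y_1)$, a linear operator $T:X_0+X_1\to Y_0+Y_1$, and constants $C,\alpha>0$ such that
\begin{enumerate}
\item[\textnormal{(i)}] $T$ maps $X_s$ into $Y_s$, and $e_k(T:X_s\to Y_s)\le Ck^{-\alpha}$ for $s=0,1$ and all $k\in\N$;
\item[\textnormal{(ii)}] for every $\theta\in(0,1)$, the operator $T:[X_0,X_1]_\theta\to[Y_0,Y_1]_\theta$ is not compact.
\end{enumerate}
\end{thm}

\begin{proof}
We use the notation of Proposition \ref{key}. Put $\rho_n=1+2^nb_n$, so that $\rho_n\ge1$ and $\int\rho_n\,d\sigma\le2$. Let $L_n=\C^{\{-N_n,\dots,N_n\}}$, with the bilinear pairing $\langle x,y\rangle=\sum_jx_jy_j$. Define entire functions $u_n:\C\to L_n$ by
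\[
u_n(\lambda)=\bigl(e^{jN_n\lambda}\bigr)_{|j|\le N_n}.
\]

Let $s\in\{0,1\}$. The vectors
\begin{equation}\label{gen}
u_n(s+\ii t)/\rho_n(e^{\ii N_nt}),\qquad t\in\R,
\end{equation}
form a compact set that spans $L_n$. Their absolutely convex hull is therefore the unit ball of a norm on $L_n$. Let $X_s$ be the $\ell_1$-sum of the spaces $L_n$ with these norms. Let $Y_s$ be the space of sequences $y=(y_k)$, $y_k\in L_k$, for which
\[
\|y\|_{Y_s}=\sup_{k\in\N}\ \sup_{t\in\R}|\langle y_k,u_k(s+\ii t)\rangle|<\infty .
\]
All four spaces are complete and embed continuously in $\prod_nL_n$, so we have two Banach couples. Writing $w=e^{\ii N_kt}$, we regard $Y_s$ as a subspace of $\ell_\infty(\N\times\partial\D)$.

To define $T$, put $P_{nk}=a_{nk}$ for $n\ne k$, and $P_{nn}=g_n$. Then $|P_{nk}|\le7$. Write $P_{nk}=\sum c_{jl}z^jw^l$ and $p=\max\{n,k\}$. By parts (ii) and (iii) of the proposition, $jN_n+lN_k\ge N_p$ whenever $c_{jl}\ne0$. For $0\le s\le1$, put
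\[
P^s_{nk}=\sum_{j,l}c_{jl}\,e^{-s(jN_n+lN_k)}z^jw^l,\qquad
K^s_{nk}=\delta_{nk}d_n+P^{1-s}_{nk}+\overline{P^s_{nk}} .
\]
Then
\begin{equation}\label{small}
|P^s_{nk}|\le7(2N_p+1)^2e^{-sN_p}.
\end{equation}
In each of the three summands of $K^s_{nk}$, the coefficient of $z^jw^l$ is $e^{s(jN_n+lN_k)}$ times a number independent of $s$. Hence there is a linear map $T_{nk}:L_n\to L_k$ such that, for all $s\in[0,1]$ and $t,t'\in\R$,
\begin{equation}\label{Tnk}
\langle T_{nk}u_n(s+\ii t),u_k(s+\ii t')\rangle=K^s_{nk}(e^{\ii N_nt},e^{\ii N_kt'}).
\end{equation}
We put $(Tx)_k=\sum_nT_{nk}x_n$.

Let us prove (i). Since $d_n$ is real, $K^0_{nk}=\overline{K^1_{nk}}$. Moreover,
\[
\frac{K^1_{nk}(z,w)}{\rho_n(z)}=\frac{a_{nk}(z,w)}{\rho_n(z)}+\delta_{nk}\frac{r_n(z,w)}{\rho_n(z)}+\frac{\overline{P^1_{nk}(z,w)}}{\rho_n(z)} .
\]
The first kernel on the right is tame by Proposition \ref{key}(i) and Remark \ref{tamerem}(1). The second is tame by Remark \ref{tamerem}(2), because $0\le r_n/\rho_n\le2^{-n}$ and $r_n/\rho_n$ has Lipschitz constant at most $C2^nN_n$. The third is tame by (\ref{small}) and the same remark. So $(K^s_{nk}/\rho_n)$ is tame for $s=0,1$.

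By (\ref{Tnk}), the rows of this kernel are the images under $T$ of the vectors (\ref{gen}). Therefore the series defining $T$ converges for $x\in X_s$, and $T$ maps the unit ball of $X_s$ into the closed absolutely convex hull of the rows. Now (i) follows from Lemma \ref{maurey}, since moving the centres of the balls into $Y_s$ at most doubles the radius.

To prove (ii), fix $\theta\in(0,1)$. Let $x^{(n)}$ be the sequence whose $n$th term is $u_n(\theta)$ and whose other terms vanish. It is the value at $\theta$ of the function $f(\lambda)=e^{(\lambda-\theta)^2}u_n(\lambda)$, placed in the $n$th summand. For $s=0,1$,
\[
\|f(s+\ii t)\|_{X_s}\le e^{1-t^2}\rho_n(e^{\ii N_nt}).
\]
The function $t\mapsto\rho_n(e^{\ii N_nt})$ has period less than $1$ and mean at most $2$. So its integral over any interval of length $1$ is at most $4$. By (\ref{poisson}), the sequence $(x^{(n)})$ is bounded in $[X_0,X_1]_\theta$.

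The functional $\varphi_k(y)=\langle y_k,u_k(\theta)\rangle$ has norm at most $1$ on $[Y_0,Y_1]_\theta$. Indeed, if $F$ is one of the functions defining this space, then $\langle F(\lambda)_k,u_k(\lambda)\rangle$ is bounded and analytic on the strip. On the line $\operatorname{Re}\lambda=s$ its modulus is at most $\|F(\lambda)\|_{Y_s}$, and the maximum principle applies. By (\ref{Tnk}) and (\ref{small}),
\[
\varphi_k(Tx^{(n)})=K^\theta_{nk}(1,1)=\delta_{nk}d_n(1,1)+o(1)\qquad\text{as }\max\{n,k\}\to\infty .
\]
Since $d_n(1,1)\ge3/4$, for all sufficiently large $n$ and all $k<n$ we get
\[
\|Tx^{(n)}-Tx^{(k)}\|_{[Y_0,Y_1]_\theta}\ge|\varphi_n(Tx^{(n)})-\varphi_n(Tx^{(k)})|\ge\frac12 .
\]
Thus $(Tx^{(n)})$ has no convergent subsequence.
\end{proof}

\begin{rem}
Theorem \ref{main} is the statement (\ref{intro}). It rules out every estimate for the entropy numbers of the interpolated operator that tends to zero together with the entropy numbers at the two ends. It also shows that the measure of non-compactness $\lim_ke_k(T)$ can vanish at both ends and be positive at every intermediate point.
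\end{rem}

\begin{thm}\label{AP}
The space $H^\infty$ does not have the approximation property.
\end{thm}

\begin{proof}
We use the isometric copy $H^\infty(\Pi)$ of $H^\infty(\D)$, where $\Pi$ is the upper half-plane. Let $Z$ be the $\ell_\infty$-sum of countably many copies of the disc algebra, regarded as a subspace of $\widetilde Z=\ell_\infty(\N\times\partial\D)$. We first map $Z$ into $H^\infty(\Pi)$; compare \cite{Wo}.

Put $B_k=2^{k^2}$ for $k\ge0$. For $k\ge1$, put $y_k=(B_{k-1}B_k)^{1/2}$ and
\[
h_k(\lambda)=\frac{\ii B_k}{\lambda+\ii B_k}-\frac{\ii B_{k-1}}{\lambda+\ii B_{k-1}},\qquad
\phi_k(\lambda)=\frac{\lambda-\ii y_k}{\lambda+\ii y_k},\qquad
\psi_k(z)=\phi_k^{-1}(z)=\ii y_k\frac{1+z}{1-z}.
\]
On $\overline\Pi$ we have $|\lambda+\ii B_k|\ge\max\{|\lambda|,B_k\}$. Hence
\[
|h_k(\lambda)|\le2\min\Bigl\{1,\frac{B_k}{|\lambda|},\frac{|\lambda|}{B_{k-1}}\Bigr\},\qquad
|1-h_k(\lambda)|\le\frac{|\lambda|}{B_k}+\frac{B_{k-1}}{|\lambda|}.
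\]
It follows that $\sum_k|h_k|\le10$, so $Jf=\sum_kh_k\cdot(f_k\circ\phi_k)$ defines a bounded operator $J:Z\to H^\infty(\Pi)$. It also follows that, for every $z\in\partial\D\setminus\{\pm1\}$,
\begin{equation}\label{peak}
|1-h_n(\psi_n(z))|+\sum_{k\ne n}|h_k(\psi_n(z))|\to0\qquad(n\to\infty).
\end{equation}

For $n\in\N$ and $z\in\partial\D$, let $x_n(z)$ be the sequence whose $k$th term is $a_{nk}(z,\cdot)$ for $k\ne n$ and $a''_n(z,\cdot)$ for $k=n$. Define $\tilde x_n(z)\in\widetilde Z$ in the same way with $a'_n$ in place of $a''_n$. Both are vector-valued polynomials in $z$. By parts (ii) and (iv) of Proposition \ref{key},
\begin{itemize}
\item $x_n(z)\in Z$;
\item $\tilde x_n$ contains only positive powers of $z$;
\item $\|x_n(z)-\tilde x_n(z)\|\le2^{4-n}$.
\end{itemize}
By Remark \ref{tamerem}, the $x_n(z)$ are the rows of a tame kernel. So, by Lemma \ref{maurey}, the set
\[
\mathcal K=\{Jx_n(z):n\in\N,\ z\in\partial\D\}
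\]
is relatively compact in $H^\infty(\Pi)$.

Let $S$ be a bounded operator on $H^\infty(\Pi)$. Then $(SJx_n(z))\circ\psi_n$ is a polynomial in $z$ with coefficients in $H^\infty(\D)$. Fix boundary values of these finitely many coefficients, and put
\[
\tau_n(S)=\int_{\partial\D}\bigl((SJx_n(z))\circ\psi_n\bigr)(z)\,d\sigma(z).
\]
For almost every $w$, the bound $|((SJx_n(z))\circ\psi_n)(w)|\le\sup_{f\in\mathcal K}\|Sf\|$ holds for all $z$ in a countable dense set, and hence for all $z$. Therefore
\begin{equation}\label{tau}
|\tau_n(S)|\le\sup_{f\in\mathcal K}\|Sf\|.
\end{equation}

For the identity operator $I$, (\ref{peak}), dominated convergence and Proposition \ref{key} give
\[
\tau_n(I)=\int a''_n(z,z)\,d\sigma+o(1)=\int a_{nn}(z,z)\,d\sigma+o(1)=d_n(1,1)+o(1).
\]
In the last step we used that $g_n(z,z)$ has mean zero and that $r_n(z,z)$ has mean at most $4^{-n}$.

Now let $Sf=\varphi(f)g$ have rank one. By the Hahn--Banach theorem, $\varphi\circ J$ extends to a bounded functional $\Phi$ on $\widetilde Z$. Then
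\[
\tau_n(S)=\int\Phi(x_n(z))\,g(\psi_n(z))\,d\sigma=\int\Phi(\tilde x_n(z))\,g(\psi_n(z))\,d\sigma+O(2^{-n}).
\]
The last integral vanishes, because $\Phi(\tilde x_n(z))$ contains only positive powers of $z$ and $g\circ\psi_n\in H^\infty(\D)$. Thus $\tau_n(S)\to0$ for every $S$ of finite rank. Applying (\ref{tau}) to $I-S$, we conclude that
\[
\sup_{f\in\mathcal K}\|f-Sf\|\ge\frac34
\]
for every such $S$. The theorem is proved.
\end{proof}

\begin{cor}
The disc algebra does not have the uniform approximation property.
\end{cor}

\begin{proof}
The uniform approximation property passes from a space to its bidual \cite{LT}, and it implies the approximation property, which passes to complemented subspaces. By the theorem of F. and M. Riesz, $H^\infty$ is complemented in the bidual of the disc algebra (see \cite{Pe}). The assertion follows from Theorem \ref{AP}.
\end{proof}

\section{Final remarks}

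\begin{rem}
The coordinate projections act boundedly on all four spaces in Theorem \ref{main}, but this does not bring the example under Calder\'on's approximation hypothesis. The spaces $Y_s$ are $\ell_\infty$-sums, and the blocks $a_{nk}$ do not become small as $k\to\infty$. Compactness at the two ends comes instead from the fact that the first $l$ levels of the tree determine all deep blocks up to an error $2^{2-l}$.
\end{rem}

\begin{rem}
~
\begin{enumerate}
\item The proof gives a small value of $\alpha$, and we have made no attempt to optimise it. We have not determined the largest exponent for which Theorem \ref{main} holds.
\item Theorem \ref{AP} is consistent with the logarithmic estimate of Bourgain and Reinov \cite{BR}. The $l$th level of our tree changes the kernel by $O(2^{-l})$, while the logarithm of the number of cell patterns at that level exceeds $8^l$.
\end{enumerate}
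\end{rem}

\end{document}
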